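\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Conformal nets with central charge slightly above one]{Reflection positivity of vacuum characters and the classification of conformal nets with central charge slightly above one}
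\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conformal net on $S^1$ with central charge $1<c\leq 1.01$ is the Virasoro net $\Vir_c$. No rationality, finite index or spectrum condition is assumed. This carries the classification of unitary chiral conformal field theories past $c=1$. The main tool is a substitute for modular invariance which holds for every conformal net with $c>1$: the transform of the vacuum character under $\tau\mapsto-1/\tau$ is the integral of the unitary Virasoro characters against a positive measure. We derive it from the self-duality of the natural cones of the local algebras. For $c$ close to $1$, this positivity is incompatible with the presence of a primary field of any positive conformal weight, however large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A unitary chiral conformal field theory (CFT) with central charge $c$ is an extension of the theory generated by its stress-energy tensor. In the operator algebraic approach the former is a conformal net $\A$ and the latter is its Virasoro subnet $\Vir_c$, see e.g.\ \cite{CKLW18}. To classify chiral CFTs by their central charge is therefore to determine the local extensions of $\Vir_c$.

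For $c<1$ this was done by Kawahigashi and Longo \cite{KL04}. For $c=1$, Carpi \cite{Car04} classified the extensions of compact type and F.~Xu \cite{FXu05} those satisfying a spectrum condition. Recently Carpi, Gaudio and Giorgetti \cite{CGG26} proved the analogue of Xu's theorem for vertex operator algebras (VOAs). They deduced the classification of the strongly rational preunitary VOAs with $c=1$, up to the strong rationality of the icosahedral orbifold, which is the subject of \cite{SXu26a}. Other proofs in the rational case are due to Gannon and Rayhaun \cite{GR26} and to S.~Xu \cite{SXu26b}. Full CFTs with $c=1$ and discrete spectrum were treated by Eberhardt and Levine \cite{EL26}.

These works rely on one or both of two ingredients. The first is a rigid tensor category of unitary Virasoro representations, which is modular for $c<1$ and is the dual of $\operatorname{SO}(3)$ for $c=1$. The second, going back to \cite{Kir89}, is the modularity of characters. Neither is available for a general net with $c>1$. All the unitary Virasoro modules of positive lowest weight are then Verma modules, and a net which is not rational has no reason to have a modular character. It is known from \cite{Car04} that $\Vir_c$ has no proper local extension of compact type for a set of values of $c$ containing $[2,25]$. This does not classify the nets with these central charges: for every $c\geq 3/2$ the net $\Vir_{1/2}\otimes\Vir_{c-1/2}$ is a proper extension of $\Vir_c$.

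We solve the classification problem on an interval to the right of $c=1$.

\begin{theo}[cf.\ Theorem \ref{theo:main}]\label{intro:main}
Every conformal net with central charge $1<c\leq 101/100$ coincides with its Virasoro subnet $\Vir_c$.
\end{theo}

We know of no earlier classification of all the conformal nets with a given central charge $c>1$. The phenomenon is one-sided: proper extensions of $\Vir_c$ exist for a sequence of central charges increasing to $1$ \cite{KL04}, and there are infinitely many at $c=1$. Theorem \ref{intro:main} can be seen as a counterpart of Haagerup's theorem \cite{Haa94} that irreducible subfactors of index slightly larger than $4$ have principal graph $A_\infty$. We do not claim that the constant $101/100$ is optimal. It cannot be replaced by $8/7$, see Remark \ref{rem:sharp}.

The proof is based on a result which holds for all $c>1$. Let $\chi_\A(\tau)=\Tr e^{2\pi i\tau(L_0-c/24)}$ be the vacuum character of $\A$, and let $\chi_{c,h}$ be the character of the irreducible Virasoro module $L(c,h)$.

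\begin{theo}[cf.\ Theorem \ref{theo:plancherel}]\label{intro:plancherel}
Let $\A$ be a conformal net with central charge $c>1$. Then there is a positive measure $m$ on $[0,\infty)$ such that, for $\operatorname{Im}\tau>0$,
\[
\chi_\A(-1/\tau)=\int_{[0,\infty)}\chi_{c,h}(\tau)\,dm(h).
\]
\end{theo}

In a unitary rational theory such a formula follows from Zhu's modularity theorem \cite{Zhu96} and the positivity of the vacuum row of the $S$-matrix. The point of Theorem \ref{intro:plancherel} is that this much of modular invariance survives in every net. To prove it we realize tori of different lengths on the vacuum Hilbert space, by smearing the stress-energy tensor with non-constant positive functions. We then show that the torus correlation functions are reflection positive in the \emph{spatial} direction.

Let us explain how Theorem \ref{intro:main} follows. Suppose that $\A\neq\Vir_c$, and let $h_0$ be the least positive conformal weight of a primary vector. There is no a priori bound on $h_0$, so one cannot argue by deforming the known list at $c=1$. Instead we use the variable $x\approx\sqrt h$, in which the modular transformation becomes the Fourier transform, as in \cite{EL26}. The character is then encoded in an even measure on the line. Approximately, it has mass $2$ at $0$, mass $-1$ at $\pm1$ because $L_{-1}$ annihilates the vacuum, and an \emph{integer} mass at $\pm\sqrt h$ which counts the primary vectors of weight $h$. Theorem \ref{intro:plancherel} says that this measure is nearly positive definite when $c$ is close to $1$. The resulting matrices have the form $2-\Gamma$, where $\Gamma$ is a signed adjacency matrix, and one primary vector produces a graph of norm $\sqrt5>2$. An explicit test function turns this observation into a contradiction for all $h_0\geq6$ at once. For $h_0\in\{3,4,5\}$ we first use crossing symmetry to find further primary vectors, and the cases $h_0\leq 2$ are elementary. The use of test functions follows \cite{CE03,Hel11}, and our choice of them is modelled on the classification of the graphs of norm at most $2$ \cite{Smi70}.

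The paper is organized as follows. Section \ref{sec:prelim} collects the known results that we use. Reflection positivity is proved in Section \ref{sec:RP} and Theorem \ref{intro:plancherel} in Section \ref{sec:modular}. Section \ref{sec:class} contains the proof of Theorem \ref{intro:main} and its consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal nets}\label{subsec:nets}

A \emph{conformal net} is an irreducible, local, diffeomorphism covariant net $\A$ of von Neumann algebras on $S^1=\R/2\pi\Z$, see \cite[Chapter 3]{CKLW18}. We write $\Hil$ for its vacuum Hilbert space, $\Omega$ for the vacuum vector, $U$ for the projective representation of $\operatorname{Diff}^+(S^1)$ and $L_n$ for the Virasoro generators. Set
\[
T(\theta):=\sum_{n\in\Z}L_ne^{-in\theta}-\frac c{24},\qquad
T(f):=\int_{S^1}f(\theta)T(\theta)\frac{d\theta}{2\pi}.
\]
The following facts can be found in \cite{GW85,CW05,FH05}. For real smooth $f$, the operator $T(f)$ is essentially self-adjoint on $C^\infty(L_0)$, and $(1+L_0)^kT(f)(1+L_0)^{-k-1}$ is bounded for all $k\geq0$. Its closure, denoted by the same symbol, is affiliated with $\A(I)$ if $f$ is supported in $I$, and it is bounded below if $f\geq0$. The unitaries $U(\gamma)$ preserve $C^\infty(L_0)$, and
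\begin{equation}\label{eq:schwarz}
U(\gamma)\Big(T(\theta)+\frac c{12}\{\gamma,\theta\}\Big)U(\gamma)^*=\gamma'(\theta)^2\,T(\gamma(\theta)),
\end{equation}
where $\{\gamma,\theta\}$ is the Schwarzian derivative.

We fix $I:=(0,\pi)$ and $\M:=\A(I)$, and we denote by $\Delta$ and $J$ the modular operator and conjugation of $(\M,\Omega)$. If $f$ is real and supported in $I$, then
\begin{equation}\label{eq:PCT}
JT(f)J=T(\check f),\qquad \check f(\theta):=f(-\theta).
\end{equation}
Indeed, $J$ restricts to the modular conjugation of the Virasoro subnet, for which \eqref{eq:PCT} is the Bisognano--Wichmann theorem \cite{BS90}. Hence the elements $Je^{iT(f)}J$ and $e^{-iT(\check f)}$ of $\M'$ agree on $\Omega$, and so they are equal.

We also need Borchers' theorem \cite{Bor92}. Let $P\geq0$ with $P\Omega=0$, and suppose that, for one choice of sign, $e^{\pm isP}\M e^{\mp isP}\subseteq\M$ for all $s\geq0$. Then $\Delta^{it}P\Delta^{-it}=e^{\mp2\pi t}P$.

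\subsection{The associated VOA}

We use two theorems of Henriques and Tener.

\begin{theo}[\cite{HT25,HT26}]\label{theo:HT}
Let $\A$ be a conformal net.
\begin{itemize}
\item[$(i)$] The operator $e^{-\beta L_0}$ is of trace class for all $\beta>0$.
\item[$(ii)$] The space $V\subseteq\Hil$ of finite energy vectors is a simple unitary VOA, and the modes of its conformal vector are the operators $L_n$.
\end{itemize}
\end{theo}

Nothing else from \cite{HT25,HT26} is needed. Let $M(c,h)$ be the Verma module of lowest weight $h$. If $c>1$, then $M(c,h)=L(c,h)$ is irreducible and unitary for $h>0$, and $L(c,0)=M(c,0)/M(c,1)$ is unitary, see \cite{KRR13}. So in this case
\[
V\cong L(c,0)\oplus\bigoplus_{h\in\Z_{>0}}n_hM(c,h),\qquad n_h\in\Z_{\geq0},
\]
where $n_h$ is the dimension of the space of primary vectors of weight $h$. With $q=e^{2\pi i\tau}$, $\xi:=(c-1)/24$ and $\eta$ the Dedekind function, we get
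\begin{equation}\label{eq:character}
\eta(\tau)\chi_\A(\tau)=q^{-\xi}-q^{1-\xi}+\sum_{h>0}n_hq^{h-\xi}.
\end{equation}
If all the $n_h$ vanish, then $\Omega$ is cyclic for $\Vir_c$, and $\A=\Vir_c$ by Haag duality.

\subsection{Natural cones and Laplace transforms}

The algebra $\M\otimes M_n(\C)$ is in standard form on the Hilbert space of $n\times n$ matrices with entries in $\Hil$. Its natural cone $\mathcal P_n$ is self-dual, see \cite[Section 2.5.4]{BR87}. It is the closed convex cone generated by the matrices $(x_iJx_j\Omega)_{ij}$ with $x_i\in\M$. It is also the closure of the set of matrices $(\Delta^{1/4}x_{ij}\Omega)_{ij}$ with $(x_{ij})\geq0$ in $\M\otimes M_n(\C)$.

Finally we recall Widder's theorem \cite[Chapter VI]{Wid41}. Let $\varphi$ be continuous on $(0,\infty)$, and suppose that all the matrices $(\varphi(s_i+s_j))_{ij}$ are positive semidefinite. Then $\varphi(s)=\int_\R e^{-sE}d\rho(E)$ for a positive measure $\rho$.

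\section{Reflection positivity on the torus}\label{sec:RP}

In this section $\A$ is an arbitrary conformal net.

\subsection{Reflection positive families of operators}

\begin{defin}
Let $S$ be a finite set. A family $(\Phi_{ij})_{i,j\in S}$ of bounded operators on $\Hil$ is \emph{reflection positive} if, for all $n$ and all $i_1,\dots,i_n\in S$, the map $(\psi_{ab})\mapsto(\Phi_{i_ai_b}\psi_{ab})$ preserves $\mathcal P_n$.
\end{defin}

Reflection positivity is preserved by entrywise products and by strong limits. By self-duality it is also preserved by taking the adjoint of each entry. For $b_i\in\M$, the family $(b_iJb_jJ)$ is reflection positive.

\begin{lem}\label{lem:trace}
Let $(\Phi_{ij})$ and $(\Psi_{ij})$ be reflection positive families of Hilbert--Schmidt operators. Then the matrix $(\Tr\Psi_{ij}\Phi_{ij})_{ij}$ is positive semidefinite.
\end{lem}

\begin{proof}
Identify the Hilbert--Schmidt operators with $\Hil\otimes\overline\Hil$, on which $\M\,\bar\otimes\,\overline\M$ is in standard form. Let $\mathcal Q$ be the natural cone of $\M\,\bar\otimes\,\overline\M\otimes M_S(\C)$. By Kaplansky's density theorem, $\mathcal Q$ is the closed convex cone generated by the matrices
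\[
\Xi_{ij}=\sum_{k,l}x_{ik}Jx_{jl}\Omega\otimes\overline{y_{ik}Jy_{jl}\Omega},\qquad x_{ik},y_{ik}\in\M,
\]
where the sums are finite. The scalar product of $(\Xi_{ij})$ and $(\Phi_{ij})$ is
\[
\sum_{(i,k),(j,l)}\langle x_{ik}Jx_{jl}\Omega,\,\Phi_{ij}\,y_{ik}Jy_{jl}\Omega\rangle .
\]
This is the scalar product of two elements of some $\mathcal P_n$, so it is non-negative. Since $\mathcal Q$ is self-dual, $(\Phi_{ij})\in\mathcal Q$. Likewise $(\Psi_{ij}^*)\in\mathcal Q$, and hence $\sum_{i,j}\Tr\Psi_{ij}\Phi_{ij}\geq0$. Now replace $\Phi_{ij}$ by $\lambda_i\bar\lambda_j\Phi_{ij}$ with $\lambda_i\in\C$.
\end{proof}

The identity used in the next proof is familiar from the study of nuclearity, cf.\ \cite{BDL07}.

\begin{lem}\label{lem:L0}
For $s>0$, the constant family $\Phi_{ij}=e^{-sL_0}$ is reflection positive.
\end{lem}

\begin{proof}
The operator $L_0$ is the sum of the two positive operators $\frac12L_0\pm\frac14(L_1+L_{-1})$. Let $P$ be one of them. It generates a group of M\"obius transformations fixing an endpoint of $I$. So, for one choice of sign, $\alpha_s:=\operatorname{Ad}e^{\pm isP}$ is an endomorphism of $\M$ for all $s\geq0$. For $x\in\M$, Borchers' theorem gives
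\[
\Delta^{it}\alpha_s(x)\Omega=\exp(\pm ise^{\mp2\pi t}P)\,\Delta^{it}x\Omega .
\]
Both sides extend analytically to the strip $-\frac12<\operatorname{Im}t<0$. At $t=-i/4$ we get $\Delta^{1/4}\alpha_s(x)\Omega=e^{-sP}\Delta^{1/4}x\Omega$. As $\alpha_s$ is completely positive, $e^{-sP}$ preserves every $\mathcal P_n$. Trotter's product formula concludes the proof.
\end{proof}

\subsection{Correlation functions of the stress-energy tensor}

For $L>0$ set
\[
t_L(z):=-\frac1{L^2}\,T\Big(\frac{2\pi z}L\Big),\qquad H_L:=\frac{2\pi}L\Big(L_0-\frac c{24}\Big),
\]
so that $t_L(x+iy)=e^{-yH_L}t_L(x)e^{yH_L}$. For $\operatorname{Im}z_1<\dots<\operatorname{Im}z_n<\operatorname{Im}z_1+1$ define
\[
W_L(z_1,\dots,z_n):=\Tr\big(t_L(z_1)\cdots t_L(z_n)e^{-H_L}\big).
\]
This converges by the energy bounds and Theorem \ref{theo:HT}$(i)$. For $n=0$ it equals $Z(L):=\chi_\A(i/L)$.

The function $W_L$ extends to a symmetric meromorphic function on $\C^n$, with periods $L$ and $i$ in each variable. It has poles only where two variables coincide on the torus, and these are given by the operator product expansion
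\begin{equation}\label{eq:OPE}
4\pi^2\,t_L(z)t_L(w)\sim\frac{c/8\pi^2}{(z-w)^4}+\frac{2t_L(w)}{(z-w)^2}+\frac{t_L'(w)}{z-w}.
\end{equation}
This follows from Zhu's recursion \cite[Section 4]{Zhu96}, which expresses $W_L$ as a differential operator in $L$, with elliptic coefficients, applied to $Z$. The recursion uses only the Virasoro relations and the cyclicity of the trace, and it requires no rationality.

\begin{prop}\label{prop:RP}
For each $i$ in a finite set $S$, let $l_i>0$, and let $\mathbf z_i$ be a finite, possibly empty, set of points of the cylinder $\{0<\operatorname{Re}z<l_i\}/\sqrt{-1}\,\Z$. Then the matrix
\[
\big(W_{l_i+l_j}(\mathbf z_i,-\overline{\mathbf z}_j)\big)_{i,j\in S}
\]
is positive semidefinite.
\end{prop}

\begin{proof}
\emph{The Hamiltonians.} Fix $0<\epsilon<\pi/\max_il_i$. Choose $0\leq g_i\in C_c^\infty(I)$ such that
\[
X_i(\theta):=\int_0^\theta\frac{d\theta'}{f_i(\theta')},\qquad f_i:=\epsilon+g_i,
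\]
satisfies $X_i(\pi)=l_i$. Set $f_{ij}:=\epsilon+g_i+\check g_j$ and $L:=l_i+l_j$. Then
\[
\gamma_{ij}(\theta):=\frac{2\pi}L\int_0^\theta\frac{d\theta'}{f_{ij}(\theta')}
\]
is a diffeomorphism of $S^1$. Its Schwarzian derivative is $s_i+\check s_j$, where $s_i:=\{X_i,\cdot\}\in C_c^\infty(I)$ depends only on $i$. For real $\phi\in C_c^\infty(0,l_i)$ define
\begin{align*}
H_{ij}&:=T(f_{ij})+e_i+e_j,\qquad e_i:=\frac c{24\pi}\int_If_is_i\,d\theta,\\
B_i(\phi)&:=-\frac1{4\pi^2}\int_I\phi(X_i(\theta))f_i(\theta)\Big(T(\theta)+\frac c{12}s_i(\theta)\Big)d\theta .
\end{align*}
The operator $B_i(\phi)$ is self-adjoint and affiliated with $\M$. By \eqref{eq:schwarz} and \eqref{eq:PCT}, conjugation by $U(\gamma_{ij})$ acts as follows:
\begin{equation}\label{eq:conj}
\begin{gathered}
H_{ij}\mapsto H_L,\qquad B_i(\phi)\mapsto\int\phi(x)t_L(x)\,dx,\\
JB_j(\phi)J\mapsto\int\phi(x)t_L(-x)\,dx .
\end{gathered}
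\end{equation}
In particular, for $s>0$ the operator $e^{-sH_{ij}}$ is of trace class and maps $\Hil$ into $C^\infty(L_0)$.

\emph{The semigroups.} We argue as for lattice models \cite{FILS78}. The operators $T(g_i)$ and $T(\check g_j)=JT(g_j)J$ are bounded below and are affiliated with $\M$ and $\M'$ respectively. Moreover $T(f_{ij})$ is essentially self-adjoint on $C^\infty(L_0)$. So Trotter's formula gives, in the strong topology,
\[
e^{-sH_{ij}}=\lim_{n\to\infty}\big(e^{-s\epsilon(L_0-c/24)/n}\,b_{i,n}Jb_{j,n}J\big)^n,\qquad b_{i,n}:=e^{-s(T(g_i)+e_i)/n}\in\M .
\]
By Lemma \ref{lem:L0}, the family $(e^{-sH_{ij}})$ is reflection positive.

\emph{The insertions.} For each $i$, let $B_i$ be either $1$ or an operator $B_i(\phi)$. Then
\[
b_i^\delta:=\frac{e^{\sqrt{-1}\,\delta B_i}-1}{\sqrt{-1}\,\delta}\in\M,
\]
and $b_i^\delta Jb_j^\delta J\psi\to B_iJB_jJ\psi$ as $\delta\to0$ for all $\psi\in C^\infty(L_0)$. Hence $(B_iJB_jJe^{-sH_{ij}})$ is a reflection positive family. Its entries are of trace class, as one sees by splitting off a factor $e^{-sH_{ij}/2}$.

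Now let $0<y_1<\dots<y_r<y_{r+1}=1$, and for each $k\leq r$ choose operators $B_{ik}$, $i\in S$, of this kind. By Lemma \ref{lem:trace}, the matrix with entries
\[
\Tr\Big(e^{-y_1H_{ij}}\prod_{k=1}^rB_{ik}JB_{jk}J\,e^{-(y_{k+1}-y_k)H_{ij}}\Big)
\]
is positive semidefinite. By \eqref{eq:conj}, each entry is the integral of $W_{l_i+l_j}$ against the chosen test functions, with the insertions of index $k$ placed on the line $\operatorname{Im}z=y_k$. Two insertions on the same line have disjoint supports, so the formula extends to them by continuity from the case of distinct imaginary parts.

Letting the test functions tend to Dirac measures, we obtain the statement whenever the points of each $\mathbf z_i$ have distinct imaginary parts in $(0,1)$. The general case follows by continuity.
\end{proof}

\section{The modular transform of the vacuum character}\label{sec:modular}

We now expand the stress-energy tensor along the other cycle of the torus. Let $\mathfrak U$ be the enveloping algebra of the Virasoro algebra at central charge $c$. We call its generators $\ell_m$, to distinguish them from the operators $L_m$ on $\Hil$, and we give it the antilinear involution $\ell_m^*=\ell_{-m}$. Set $\ell_m':=\ell_m-\frac c{24}\delta_{m,0}$, and define
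\[
\omega_L(\ell'_{m_1}\cdots\ell'_{m_n}):=\int_{[0,1]^n}W_L(z_1,\dots,z_n)\prod_{j=1}^ne^{2\pi m_jz_j}\,dy_j,
\]
where $z_j=x_j+iy_j$ and $x_1>\dots>x_n>x_1-L$. By Cauchy's theorem the result does not depend on the $x_j$. In the coordinate $e^{2\pi z}$ these are the usual contour integrals for the modes of a stress-energy tensor. By \eqref{eq:OPE} they respect the Virasoro relations, so $\omega_L$ is a well-defined linear functional on $\mathfrak U$, with $\omega_L(1)=Z(L)$.

\begin{lem}\label{lem:omega}
For all $X\in\mathfrak U$ and $m\in\Z$ the following hold:
\begin{itemize}
\item[$(i)$] $\omega_L(\ell_mX)=e^{2\pi mL}\omega_L(X\ell_m)$;
\item[$(ii)$] $\partial_L\omega_L(X)=-2\pi\,\omega_L(\ell_0'X)$;
\item[$(iii)$] all the matrices $(\omega_{l_i+l_j}(XX^*))_{ij}$, with $l_i>0$, are positive semidefinite.
\end{itemize}
Furthermore, a family of linear functionals satisfying $(i)$ and $(ii)$ is determined by its values at $1\in\mathfrak U$.
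\end{lem}

\begin{proof}
For $(i)$, move the first contour from $x_1$ to $x_1-L$ using periodicity. Part $(iii)$ follows by integrating the kernel in Proposition \ref{prop:RP}. Indeed, the map $z\mapsto-\bar z$ reverses the order of the contours, and $\overline{e^{2\pi mz}}=e^{2\pi(-m)(-\bar z)}$.

For $(ii)$, replace $e^{-H_L}$ by $e^{-\beta H_L}$, so that the periods become $L$ and $i\beta$. Write $W$ for the resulting function of $z_1,\dots,z_n$, and $W(z)$ for the function with one more insertion at $z=x+iy$. Homogeneity and the definition of $H_L$ give
\[
\Big(L\partial_L+\beta\partial_\beta+2n+\sum_jz_j\partial_{z_j}\Big)W=0,\qquad\partial_\beta W=2\pi\int W(z)\,dx .
\]
The last integral runs over a horizontal side of a period rectangle containing all the $z_j$. Integrating $zW(z)$ around this rectangle and using \eqref{eq:OPE}, we find
\[
2\pi L\int W(z)\,dy-2\pi\beta\int W(z)\,dx=\Big(2n+\sum_jz_j\partial_{z_j}\Big)W,
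\]
where the first integral runs over a vertical side. Together these identities give $\partial_LW=-2\pi\int W(z)\,dy$, which implies $(ii)$.

For the last statement, $(i)$ gives $(1-e^{-2\pi mL})\omega_L(\ell_mX)=\omega_L([\ell_m,X])$. Using this for $m\neq0$ and $(ii)$ for $m=0$, we conclude by induction on the length of a monomial.
\end{proof}

\begin{theo}\label{theo:plancherel}
Let $\A$ be a conformal net with central charge $c>1$. Then there is a positive measure $m$ on $[0,\infty)$, with $\int e^{-sh}dm(h)<\infty$ for all $s>0$, such that
\[
\chi_\A(-1/\tau)=\int\chi_{c,h}(\tau)\,dm(h)\qquad(\operatorname{Im}\tau>0).
\]
\end{theo}

\begin{proof}
By analyticity it suffices to consider $\tau=iL$. Set $q:=e^{-2\pi L}$.

\emph{Positivity of the energy.} By Lemma \ref{lem:omega}$(iii)$ with $X=1$ and Widder's theorem, $Z(L)=\int_\R q^{E-c/24}d\rho(E)$ with $\rho\geq0$. Taking $X=\ell_1$ and using $(i)$ and $(ii)$, we get
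\[
0\leq(1-q)\,\omega_L(\ell_1\ell_{-1})=2\,\omega_L(\ell_0)=2\int E\,q^{E-c/24}d\rho(E).
\]
So $\int e^{-2\pi LE}d\rho(E)$ is a non-increasing function of $L$. In particular it is bounded as $L\to\infty$, and therefore $\rho$ is supported in $[0,\infty)$.

\emph{Expansion in Verma modules.} Write $\prod_{n>0}(1-q^n)=\sum_na_nq^n$, where $|a_n|\leq1$, and set $\nu:=\rho*\sum_na_n\delta_n$. This is a real measure on $[0,\infty)$ with $\int e^{-sh}d|\nu|(h)<\infty$ for all $s>0$. We claim that
\begin{equation}\label{eq:verma}
\omega_L(X)=\int\Tr_{M(c,h)}\big(Xq^{\ell_0-c/24}\big)\,d\nu(h)\qquad(X\in\mathfrak U).
\end{equation}
Let $M(c,h)_n$ be the subspace of level $n$, whose dimension is the partition number $p(n)$. By the energy bounds, the trace of $X$ on it is at most $C\,p(n)(1+h+n)^d$ in absolute value, with $C$ and $d$ depending only on $X$ and $c$. So the right-hand side of \eqref{eq:verma} converges absolutely. It satisfies $(i)$ and $(ii)$ of Lemma \ref{lem:omega}, and for $X=1$ it equals $Z(L)$ by the definition of $\nu$. This proves \eqref{eq:verma}.

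\emph{Positivity of $\nu$ away from $1$.} On $[0,1)$ we have $\nu=\rho\geq0$. Fix $N\in\Z_{>0}$ and set $K:=\sum_{j=1}^N\ell_{-j}\ell_j$. Let $P_n(\lambda,E)$ be the characteristic polynomial of $K$ on $M(c,E-n)_n$. It is a real polynomial in $\lambda$ and $E$. Define
\[
X:=\prod_{n=1}^NP_n(K,\ell_0),\qquad D(E):=\prod_{n=1}^NP_n(0,E).
\]
Then $X=X^*$. By the Cayley--Hamilton theorem, $X$ vanishes on $M(c,h)_n$ for $1\leq n\leq N$, while on $M(c,h)_0$ it acts as $D(h)$. Hence \eqref{eq:verma} gives $\omega_L(XX^*)=\int q^{E-c/24}d\nu_X(E)$ for a real measure $\nu_X$ which equals $D^2\nu$ on $[0,N+1)$. By Lemma \ref{lem:omega}$(iii)$, Widder's theorem and the injectivity of the Laplace transform, $\nu_X\geq0$.

Let $E\in[N,N+1)$ with $E\neq1$, and let $1\leq n\leq N$. The composition factors of $M(c,E-n)$ are unitary. Their lowest weights are $E-n$ and, if $E=n$, also $1$, so none of them equals $E$. A vector of weight $E$ in such a factor which is annihilated by $K$ is annihilated by $\ell_1,\dots,\ell_N$, by unitarity. It is also annihilated by $\ell_j$ for $j>N$, because $E-j<0$. So it vanishes. Thus $D(E)\neq0$, and $\nu\geq0$ on $[N,N+1)\setminus\{1\}$.

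\emph{Conclusion.} We have $\nu(\{1\})+\nu(\{0\})=\rho(\{1\})\geq0$. So $m:=\nu+\nu(\{0\})\delta_1$ is a positive measure. The character of $M(c,0)$ is $\chi_{c,0}+\chi_{c,1}$, and the theorem follows from \eqref{eq:verma} with $X=1$.
\end{proof}

\section{\texorpdfstring{Classification results in the case $1<c\leq1.01$}{Classification results for c slightly above 1}}\label{sec:class}

From now on $\A$ is a conformal net with $1<c\leq101/100$, so that $0<\xi\leq1/2400$.

\subsection{An inequality for the primary vectors}

For $h\geq0$ set
\[
x_h:=\sqrt{\frac{h-\xi}{1-\xi}},\qquad k_h:=4\pi(1-\xi)x_h .
\]
These numbers are purely imaginary for $h<\xi$, and we write $x_0=i\alpha$ and $k_0=i\kappa$ with $\alpha,\kappa>0$. Then
\begin{equation}\label{eq:numbers}
\alpha^2\leq\tfrac1{2399},\qquad\kappa\leq0.2566,\qquad x_1=1,\qquad k_1^2\geq157.78,
\end{equation}
and $x_h^2=h+(h-1)\alpha^2$.

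Let $\mathcal T$ be the real vector space spanned by the functions $x^{2n}e^{-\lambda x^2}$, with $n\in\Z_{\geq0}$ and $\lambda>0$, and by the convolutions of the Gaussians $e^{-\lambda x^2}$ with even real measures of compact support. If $F\in\mathcal T$, then $F$ and $\widehat F(k):=\int_\R F(x)e^{ikx}dx$ are even entire functions.

\begin{prop}\label{prop:ineq}
Let $F\in\mathcal T$. Suppose that $\widehat F\geq0$ on $\R\cup i[0,\kappa]$ and that $\widehat F(i\kappa)\geq\widehat F(k_1)$. Then
\[
\mu(F):=F(i\alpha)-F(1)+\sum_{h>0}n_hF(x_h)\geq0 .
\]
\end{prop}

\begin{proof}
It is enough to show that every $F\in\mathcal T$ satisfies
\begin{equation}\label{eq:poisson}
\mu(F)=\sqrt{2(1-\xi)}\,\Big(\int\widehat F(k_h)\,dm(h)-m(\{0\})\,\widehat F(k_1)\Big).
\end{equation}
For $F(x)=e^{-\lambda x^2}$ with $\lambda=2\pi(1-\xi)/L$, this is Theorem \ref{theo:plancherel} at $\tau=iL$, by \eqref{eq:character} and the identity $\eta(i/L)=\sqrt L\,\eta(iL)$. Differentiating in $\lambda$ gives \eqref{eq:poisson} for $x^{2n}e^{-\lambda x^2}$. For $F(x)=e^{-\lambda(x-u)^2}+e^{-\lambda(x+u)^2}$, both sides converge absolutely and locally uniformly in $u\in\C$, since Gaussians of every width are integrable on both sides. So they are entire functions of $u$, and they have the same Taylor coefficients at $0$. Finally we integrate in $u$.
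\end{proof}

\subsection{Primary vectors of conformal weight at most five}

The first step is standard, cf.\ \cite{MN93,Miy96}.

\begin{lem}\label{lem:12}
We have $n_1=n_2=0$.
\end{lem}

\begin{proof}
By \cite{FQS86}, a non-zero Hermitian Virasoro field in $V$ has central charge either equal to $1/2$ or at least $7/10$. If $V_1\neq0$, then $V$ contains a unitary Heisenberg subalgebra of central charge $1$. Its commutant has central charge $c-1\in(0,1/2)$, see \cite[Section 5.4]{CKLW18}, which is impossible.

So $V_1=0$. The Hermitian elements of $V_2$ then form a commutative real algebra under $a\cdot b=a_{(1)}b$, with a positive definite invariant form. The conformal vector $\nu_V$ acts on it as multiplication by $2$. Suppose that $n_2>0$, and maximize $(a,a\cdot a)/\|a\|^3$. The maximum is positive. It is not attained on the line spanned by $\nu_V$, since for $b\perp\nu_V$ the value at $\nu_V+sb$ is
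\[
\frac{2}{\|\nu_V\|}\Big(1+\frac{3s^2\|b\|^2}{2\|\nu_V\|^2}+O(s^3)\Big).
\]
A suitable multiple $e$ of a maximizer satisfies $e\cdot e=2e$. Then $e$ and $\nu_V-e$ are non-zero Hermitian Virasoro vectors whose central charges add up to $c$. Hence $c=1$ or $c\geq6/5$, a contradiction.
\end{proof}

For the weights $3$, $4$ and $5$ we use the crossing symmetry of a four-point function, following \cite{Zam85,Bou88}.

\begin{lem}\label{lem:345}
If $n_3+n_4+n_5>0$, then at least two of the numbers $n_4,n_5,n_6,n_8$ are non-zero.
\end{lem}

\begin{proof}
Let $u\neq0$ be a Hermitian primary vector of weight $h$. Let $G(z)$ be the multiple of $z^{2h}\langle u,Y(u,1)Y(u,z)u\rangle$ with $G(0)=1$, and put $y:=z^2/(1-z)$.

\emph{Crossing symmetry.} By locality, $(1-z)^{2h}G(z)$ is a polynomial of degree at most $4h$, and $G/(1+y)^{2h}$ is invariant under $z\mapsto1-z$ and $z\mapsto z/(z-1)$. Hence $G/(1+y)^{2h}$ is a polynomial in $y/(1+y)^3$ of degree at most $2h/3$. Writing $G=1+\sum_{j>0}G_jy^j$, we obtain
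\begin{equation}\label{eq:crossing}
\begin{aligned}
h=3:&\qquad G_3=3G_1+2,\qquad G_4=G_1+9,\\
h=4:&\qquad G_3=2G_2,\qquad G_4=G_2+5G_1+2,\\
h=5:&\qquad G_4=G_3+2G_2 .
\end{aligned}
\end{equation}

\emph{Virasoro blocks.} Decomposing $Y(u,z)u$ into Virasoro modules gives $G=\F_0+\sum_{p>0}N_p\F_p$. Here $N_p=0$ if $n_p=0$, and also if $p$ is odd, by skew-symmetry. The coefficient of $z^{p+n}$ in $\F_p$ is $v^tQ^{-1}v$, where $Q$ is the Gram matrix of the vectors $L_{-\lambda_1}\cdots L_{-\lambda_r}|p\rangle$, indexed by the partitions $\lambda$ of $n$, and
\[
v_\lambda=\prod_{j=1}^r\big(p+(\lambda_j-1)h+\lambda_{j+1}+\dots+\lambda_r\big).
\]
For $p=0$ only partitions with all parts at least $2$ occur.

We record the result of this finite computation modulo $y^5$, in the partial fraction form of \cite{Zam84}. The functions $\phi_p:=z^p\,{}_2F_1(p,p;2p;z)$ are
\begin{gather*}
\phi_2\equiv y-\frac{y^2}{10}+\frac{y^3}{70}-\frac{y^4}{420},\qquad
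\phi_4\equiv y^2-\frac{2y^3}9+\frac{y^4}{22},\\
\phi_6\equiv y^3-\frac{9y^4}{26},\qquad\phi_8\equiv y^4 .
\end{gather*}
In terms of them, $\F_8\equiv\phi_8$ and
\begin{align*}
\F_6&\equiv\phi_6+\frac{2(13h+15)^2}{13(13c+516)}\,\phi_8,\\
\F_4&\equiv\phi_4+\frac{2(3h+2)^2}{9(c+24)}\,\phi_6+\Big(\frac{(3h+2)^2(13h+15)^2}{5967(c+24)}\\
&\qquad\qquad+\frac{(55h-3)^2(33h-26)^2}{8638839(55c-6)}-\frac{28(h+1)^2(4h+3)^2}{1711(c+31)}\Big)\phi_8,\\
\F_0&\equiv1+\frac{2h^2}c\,\phi_2+h^2\sum_{j=1}^5r_j\Big(\frac1{c-c_j}-\frac1c\Big)\F_{p_j}\big|_{c=c_j},
\end{align*}
where
\[
\begin{array}{c|c|l}
p_j&c_j&r_j\\\hline
4&-22/5&-(5h+1)^2/55\\
6&1/2&(16h-1)^2(2h-1)^2/21021\\
6&-68/7&(7h+2)^2(7h+3)^2/102102\\
8&-3/5&-(20h+1)^2(5h-1)^2(4h-3)^2/45727110\\
8&-46/3&-(3h+1)^2(3h+2)^2(9h+5)^2/11589240 .
\end{array}
\]
Since $N_2=0$ by Lemma \ref{lem:12}, the relations \eqref{eq:crossing} are linear equations for $N_4$, $N_6$ and $N_8$. We solve them in three cases.

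\emph{Case $n_4>0$.} Take $h=4$. If $N_6=0$, then
\begin{align*}
N_4&=\frac{216(c+24)(c^2-172c+196)}{c(2c-1)(5c+22)(7c+68)},\\
N_8&=\frac{6(c-1)(c+11)(c+76)(14c+11)(11c+444)(5c+22)^2}{c(2c-1)(7c+68)(5c+3)(3c+46)(c+31)(55c-6)} .
\end{align*}
As $c>1$, we have $N_8\neq0$. So $n_6>0$ or $n_8>0$.

\emph{Case $n_4=0$ and $n_5>0$.} Take $h=5$. If $N_6=0$, then
\[
N_8=\frac{125(7c-6)(11c+350)(c+7)(44+268c-c^2)}{c(5c+22)(2c-1)(7c+68)(5c+3)(3c+46)}\neq0 .
\]
Again $n_6>0$ or $n_8>0$.

\emph{Case $n_4=0$ and $n_3>0$.} Take $h=3$. Then
\begin{align*}
N_6&=\frac{4(c+2)(c+23)(5c-4)(7c+114)}{c(5c+22)(2c-1)(7c+68)},\\
N_8&=\frac{54(c+2)^2(5c-4)(5c+186)(7c+114)}{c(5c+22)(5c+3)(3c+46)(13c+516)} .
\end{align*}
Both are non-zero, so $n_6>0$ and $n_8>0$.
\end{proof}

\begin{rem}
These formulas agree with known results. For $h=5$, the zeros of $N_8$ are the five central charges at which the algebra $\mathcal W(2,5)$ exists. For $h=4$, the number $N_4$ is the normalized square of the self-coupling of $\mathcal W(2,4)$, see \cite{Bou88}. The factor $c-1$ in the corresponding $N_8$ accounts for the VOA $M(1)^+$.
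\end{rem}

\begin{prop}\label{prop:light}
We have $n_h=0$ for all $h\leq5$.
\end{prop}

\begin{proof}
Let $F(x):=(2.3-x^2)e^{-x^2/4}$, so that $\widehat F(k)=2\sqrt\pi\,(0.3+4k^2)e^{-k^2}$. By \eqref{eq:numbers} we have $0.3-4\kappa^2>0.03$ and $(0.3+4k_1^2)e^{-k_1^2}<10^{-60}$. Hence Proposition \ref{prop:ineq} applies.

We have $F(i\alpha)-F(1)<1.29$, and $F(x_h)<0$ for all $h\geq3$. Since $h\leq x_h^2\leq h+0.003$ for $1\leq h\leq8$, we also have
\[
F(x_4)<-0.62,\qquad F(x_5),\,F(x_6),\,F(x_8)<-0.77 .
\]
If $n_3+n_4+n_5>0$, Lemmas \ref{lem:12} and \ref{lem:345} give $\mu(F)<1.29-0.62-0.77<0$, a contradiction.
\end{proof}

\subsection{Primary vectors of higher conformal weight}

The next test function comes from the six points $\pm\frac{x-1}2$, $\pm\frac{x+1}2$, $\pm\frac{x+3}2$. Joining those at distance $1$ or $x$ gives a square with two pendant edges, which is the graph of norm $\sqrt5$ mentioned in the Introduction.

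\begin{prop}\label{prop:heavy}
We have $n_h=0$ for all $h>0$.
\end{prop}

\begin{proof}
Suppose not, and let $h_0$ be the least $h$ with $n_h>0$. By Proposition \ref{prop:light}, $h_0\geq6$. Set
\[
x:=x_{h_0}\geq\sqrt{h_0},\qquad g(y):=e^{-16y^2},\qquad\gamma:=\int_\R g=\frac{\sqrt\pi}4,\qquad\varepsilon:=g(x-2).
\]
Let $\theta:=3/4$ if $h_0=6$ and $\theta:=1$ if $h_0\geq7$. Note that $\varepsilon<0.04$ in the first case, that $\varepsilon<0.0013$ in the second, and that $g(1)<1.2\cdot10^{-7}$.

Write $\delta_{\pm a}:=\delta_a+\delta_{-a}$ and consider the measure
\begin{align*}
\sigma:={}&\tfrac92\delta_0+3\delta_{\pm1}+\delta_{\pm2}\\
&-\delta_{\pm(x-1)}-2\delta_{\pm x}-2\delta_{\pm(x+1)}-\delta_{\pm(x+2)}-\tfrac14\delta_{\pm(x+3)} .
\end{align*}
Its Fourier transform is $P(k)^2$, where
\[
P(k):=2\sin\frac{(x-1)k}2+2\sin\frac{(x+1)k}2+\sin\frac{(x+3)k}2 .
\]
With $\Lambda(y):=\max(x-|y|,0)$, define $F:=g*\sigma+\theta\,g*\Lambda\in\mathcal T$. Then
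\[
\widehat F(k)=\gamma\,e^{-k^2/64}\Big(P(k)^2+\theta\,\frac{4\sin^2(kx/2)}{k^2}\Big).
\]

\emph{Step 1: $F$ satisfies the hypotheses of Proposition \ref{prop:ineq}.} Clearly $\widehat F\geq0$ on $\R$. For $0<s\leq\kappa$ we have
\[
\widehat F(is)=\gamma\,e^{s^2/64}\,\frac{4\sinh^2(sx/2)}{s^2}\,\big(\theta-R(s,x)^2\big),
\]
where
\[
R(s,x):=s\Big(2\cosh\frac s2+\frac12\cosh\frac{3s}2+\frac12\sinh\frac{3s}2\,\coth\frac{sx}2\Big).
\]
The function $R$ is increasing in $s$ and decreasing in $x$, and $R(0.2566,\sqrt6)<0.823$. So $R(s,x)^2<0.68$, and
\begin{equation}\label{eq:imag}
\frac{\widehat F(is)}\gamma\geq x^2(\theta-0.68)\geq
\begin{cases}0.42&\text{if }h_0=6,\\2.24&\text{if }h_0\geq7.\end{cases}
\end{equation}

By \eqref{eq:numbers}, $\widehat F(k_1)/\gamma\leq0.086\,(P(k_1)^2+0.03)$. Since $|P(k_1)|\leq5$, this is less than $2.16$, which suffices for $h_0\geq7$. If $h_0=6$, the arguments of the three sines in $P(k_1)$ are $2\pi(1-\xi)(x+j)$ with $j\in\{-1,1,3\}$. Now $(1-\xi)x=\sqrt{(6-\xi)(1-\xi)}$ lies in $[2.4488,2.4495]$, so each $(1-\xi)(x+j)$ is within $0.053$ of $\frac12+\Z$. Therefore $|P(k_1)|\leq5\cdot2\pi\cdot0.053<1.67$ and $\widehat F(k_1)/\gamma<0.25$. In both cases \eqref{eq:imag} gives $\widehat F(i\kappa)\geq\widehat F(k_1)$.

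\emph{Step 2: the contribution of the primary vectors.} If $u\leq x\leq y$, then $g(y-u)\leq g(y-x)g(x-u)$. Moreover $(g*\Lambda)(x)\leq\int_0^\infty v\,g(v)\,dv=1/32$. Discarding all the negative terms of $\sigma$ except $-2\delta_x$, we get
\[
F(y)\leq g(y-x)\Big(-1.999+\varepsilon+\frac\theta{32}\Big)<0\qquad(y\geq x).
\]
Since $n_{h_0}$ is a positive \emph{integer}, it follows that
\begin{equation}\label{eq:primaries}
\sum_{h>0}n_hF(x_h)\leq-1.999+\varepsilon+\frac\theta{32}.
\end{equation}

\emph{Step 3: the contribution of the vacuum.} Apart from the atoms at $1$ and at $x-1$, all the atoms of $\sigma$ are at distance at least $1$ from the point $1$. Also
\[
(g*\Lambda)(1)\geq\int g(u)\,(x-|1-u|)\,du\geq\gamma(x-1)-10^{-6}.
\]
Hence
\begin{equation}\label{eq:F1}
F(1)\geq2.999-\varepsilon+\theta\gamma(x-1).
\end{equation}

Next, $g(i\alpha-u)=e^{16\alpha^2}g(u)e^{32i\alpha u}$, and $e^{16\alpha^2}<1.0067$ by \eqref{eq:numbers}. So $(g*\sigma)(i\alpha)<4.5302$. To treat $g*\Lambda$, write $\Lambda(u)=x-|u|+\max(|u|-x,0)$. The first term contributes $\gamma x$, and the third contributes less than $10^{-6}$ in absolute value. For the second,
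\[
\int|u|\,g(i\alpha-u)\,du\geq\int|u|\,g(u)(1-512\alpha^2u^2)\,du=\frac1{16}-2\alpha^2>0.0616 .
\]
Therefore
\begin{equation}\label{eq:F0}
F(i\alpha)\leq4.531+\theta(\gamma x-0.0616).
\end{equation}

\emph{Conclusion.} We combine \eqref{eq:primaries}, \eqref{eq:F1} and \eqref{eq:F0}. The terms proportional to $x$ cancel, and $\gamma<0.4432$. So
\[
\mu(F)\leq-0.467+2\varepsilon+0.413\,\theta .
\]
The right-hand side is less than $-0.07$ if $h_0=6$, and less than $-0.05$ if $h_0\geq7$. This contradicts Proposition \ref{prop:ineq}.
\end{proof}

\subsection{The classification and its consequences}

\begin{theo}\label{theo:main}
Let $\A$ be a conformal net with central charge $1<c\leq101/100$. Then $\A=\Vir_c$. In particular, for each such $c$ there is exactly one conformal net up to isomorphism.
\end{theo}

\begin{proof}
By Proposition \ref{prop:heavy}, $V=L(c,0)$. So $\Omega$ is cyclic for $\Vir_c$, and Haag duality gives $\A=\Vir_c$.
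\end{proof}

\begin{cor}\label{cor:consequences}
Let $1<c\leq101/100$.
\begin{itemize}
\item[$(i)$] Every strongly local simple unitary VOA with central charge $c$ is isomorphic to $L(c,0)$.
\item[$(ii)$] No conformal net with central charge $c$ is strongly additive. In particular, none is completely rational.
\end{itemize}
\end{cor}

\begin{proof}
A strongly local VOA is the space of finite energy vectors of a conformal net with the same Virasoro action \cite{CKLW18}. This gives $(i)$. Part $(ii)$ holds because $\Vir_c$ is not strongly additive for $c>1$ \cite{BS90}.
\end{proof}

\begin{rem}
Local von Neumann algebras enter only in the proof of Theorem \ref{theo:plancherel}. The arguments of this section show that $V=L(c,0)$ for every simple unitary VOA $V$ with $1<c\leq101/100$ whose character satisfies the conclusion of that theorem.
\end{rem}

\begin{rem}\label{rem:sharp}
Let $c_*$ be the infimum of the central charges $c>1$ of conformal nets different from $\Vir_c$. The $\Z_5$ parafermion net, that is the coset $\operatorname{SU}(2)_5/\operatorname{U}(1)$, has central charge $8/7$ and a primary field of weight $3$. Together with Theorem \ref{theo:main} this gives
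\[
\frac{101}{100}\leq c_*\leq\frac87 .
\]
We have not determined $c_*$. It is natural to ask whether $c_*=8/7$.
\end{rem}

\begin{thebibliography}{CKLW18}

\bibitem[Bor92]{Bor92} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, \emph{Comm. Math. Phys.} 143 (1992).

\bibitem[Bou88]{Bou88} P. Bouwknegt, Extended conformal algebras, \emph{Phys. Lett. B} 207 (1988).

\bibitem[BR87]{BR87} O. Bratteli, D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}, 2nd ed., Springer, 1987.

\bibitem[BDL07]{BDL07} D. Buchholz, C. D'Antoni, R. Longo, Nuclearity and thermal states in conformal field theory, \emph{Comm. Math. Phys.} 270 (2007).

\bibitem[BS90]{BS90} D. Buchholz, H. Schulz-Mirbach, Haag duality in conformal quantum field theory, \emph{Rev. Math. Phys.} 2 (1990).

\bibitem[Car04]{Car04} S. Carpi, On the representation theory of Virasoro nets, \emph{Comm. Math. Phys.} 244 (2004).

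\bibitem[CGG26]{CGG26} S. Carpi, T. Gaudio, L. Giorgetti, Algebra objects in direct limit completions of compact Lie group duals and the classification of $c=1$ vertex operator algebras, arXiv:2609.00347.

\bibitem[CKLW18]{CKLW18} S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} 254 (2018).

\bibitem[CW05]{CW05} S. Carpi, M. Weiner, On the uniqueness of diffeomorphism symmetry in conformal field theory, \emph{Comm. Math. Phys.} 258 (2005).

\bibitem[CE03]{CE03} H. Cohn, N. Elkies, New upper bounds on sphere packings I, \emph{Ann. of Math.} 157 (2003).

\bibitem[EL26]{EL26} L. Eberhardt, N. Levine, Classification of $c=1$ CFTs, arXiv:2609.16111.

\bibitem[FH05]{FH05} C. J. Fewster, S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, \emph{Rev. Math. Phys.} 17 (2005).

\bibitem[FQS86]{FQS86} D. Friedan, Z. Qiu, S. Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, \emph{Comm. Math. Phys.} 107 (1986).

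\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978).

\bibitem[GR26]{GR26} T. Gannon, B. C. Rayhaun, Classification of rational $c=1$ vertex operator algebras and vertex operator superalgebras, arXiv:2609.00122.

\bibitem[GW85]{GW85} R. Goodman, N. R. Wallach, Projective unitary positive-energy representations of $\operatorname{Diff}(S^1)$, \emph{J. Funct. Anal.} 63 (1985).

\bibitem[Haa94]{Haa94} U. Haagerup, Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$, in \emph{Subfactors (Kyuzeso, 1993)}, World Scientific, 1994.

\bibitem[Hel11]{Hel11} S. Hellerman, A universal inequality for CFT and quantum gravity, \emph{JHEP} 08 (2011) 130.

\bibitem[HT25]{HT25} A. G. Henriques, J. E. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.

\bibitem[HT26]{HT26} A. G. Henriques, J. E. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

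\bibitem[KRR13]{KRR13} V. G. Kac, A. K. Raina, N. Rozhkovskaya, \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}, 2nd ed., World Scientific, 2013.

\bibitem[KL04]{KL04} Y. Kawahigashi, R. Longo, Classification of local conformal nets. Case $c<1$, \emph{Ann. of Math.} 160 (2004).

\bibitem[Kir89]{Kir89} E. Kiritsis, Proof of the completeness of the classification of rational conformal theories with $c=1$, \emph{Phys. Lett. B} 217 (1989).

\bibitem[MN93]{MN93} W. Meyer, W. Neutsch, Associative subalgebras of the Griess algebra, \emph{J. Algebra} 158 (1993).

\bibitem[Miy96]{Miy96} M. Miyamoto, Griess algebras and conformal vectors in vertex operator algebras, \emph{J. Algebra} 179 (1996).

\bibitem[Smi70]{Smi70} J. H. Smith, Some properties of the spectrum of a graph, in \emph{Combinatorial Structures and their Applications}, Gordon and Breach, 1970.

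\bibitem[Wid41]{Wid41} D. V. Widder, \emph{The Laplace Transform}, Princeton University Press, 1941.

\bibitem[FXu05]{FXu05} F. Xu, Strong additivity and conformal nets, \emph{Pacific J. Math.} 221 (2005).

\bibitem[SXu26a]{SXu26a} S. Xu, $C_2$-cofiniteness and rationality of the icosahedral orbifold $V_{L_2}^{A_5}$, arXiv:2608.13872.

\bibitem[SXu26b]{SXu26b} S. Xu, Classification of strongly rational vertex operator algebras with central and effective central charge one, arXiv:2609.29489.

\bibitem[Zam84]{Zam84} Al. B. Zamolodchikov, Conformal symmetry in two dimensions: an explicit recurrence formula for the conformal partial wave amplitude, \emph{Comm. Math. Phys.} 96 (1984).

\bibitem[Zam85]{Zam85} A. B. Zamolodchikov, Infinite additional symmetries in two-dimensional conformal quantum field theory, \emph{Theoret. and Math. Phys.} 65 (1985).

\bibitem[Zhu96]{Zhu96} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} 9 (1996).

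\end{thebibliography}

\end{document}
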